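\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}

\newcommand{\LL}{\mathbf{L}}
\newcommand{\vlm}{V_{\lambda+1}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\rest}{{\restriction}}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\rng}{\operatorname{rng}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\WO}{\mathrm{WO}}
\newcommand{\DC}{\mathrm{DC}}

\title{The Measurability of $\lambda^{++}$ in $L(V_{\lambda+1})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
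\maketitle

\begin{abstract}
Under the Axiom of Determinacy, both $\omega_1$ and $\omega_2$ are measurable. Assuming the large cardinal axiom $I_0$, Woodin proved the analogue of the first fact: $\lambda^+$ is measurable in $L(\vlm)$.

We prove the analogue of the second. Under $I_0$, the model $L(\vlm)$ satisfies that $\lambda^{++}$ is measurable, and in particular regular. We also show that every subset of $\lambda^+$ in this model is $\Delta_1$-definable with parameters over $H(\lambda^+)$, and that its club filter on $\lambda^+$ is normal.
\end{abstract}

\section{Introduction}

The axiom $I_0$ asserts that for some $\lambda$ there is an elementary embedding $j:L(\vlm)\to L(\vlm)$ with critical point below $\lambda$. Much of its interest comes from an analogy discovered by Woodin: under $I_0$, the model $L(\vlm)$ behaves like $L(\mathbb R)$ under the Axiom of Determinacy (AD), with $\lambda$ in the role of $\omega$.

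The theory of cardinals under AD begins with three theorems of Solovay: $\omega_1$ is measurable, every subset of $\omega_1$ is constructible from a real, and $\omega_2$ is measurable. Kunen later showed that every function on $\omega_1$ is dominated on a club by the ranks of the restrictions of a single wellfounded tree. (See \cite{Kanamori,Jackson}.)

On the side of $I_0$, Woodin proved that in $L(\vlm)$ the cardinal $\lambda^+$ is measurable, a coding lemma holds, and $\Theta$ is a limit of measurable cardinals \cite{Woodin,Kafkoulis,Dimonte}. Here $\Theta$ is the supremum of the ordinals onto which $\vlm$ can be mapped. Cramer \cite{Cramer15} proved the perfect set property and showed that the weak $\omega$-club filter on $\lambda^+$ is an ultrafilter. Goldberg \cite{Goldberg} showed that every $\lambda^+$-complete filter on an ordinal below $\Theta$ extends to a $\lambda^+$-complete ultrafilter.

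These results do not locate the next measurable cardinal after $\lambda^+$, or even the next regular one. The choice principle available in $L(\vlm)$ is $\DC_\lambda$, which leaves open the possibility that $\lambda^{++}$ has cofinality $\lambda^+$. As far as we know, that possibility had not been excluded. Our first main result settles the matter.

\begin{theorem*}[A]
Assume $I_0$ holds at $\lambda$. Then $L(\vlm)$ satisfies that $\lambda^{++}$ is measurable. Moreover, in $L(\vlm)$, $\lambda^{++}$ is the ultrapower of $\lambda^+$ by a normal ultrafilter concentrating on the ordinals of cofinality $\omega$.
\end{theorem*}

To prove this we need to make $\lambda^+$ many choices. Woodin's coding lemma provides choice sets whose complexity is bounded below $\Theta$. Our second main result lowers the complexity far enough for boundedness arguments to apply.

\begin{theorem*}[B]
Assume $I_0$ holds at $\lambda$. Then the following hold in $L(\vlm)$.
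\begin{enumerate}
\item Every relation $R\subseteq\lambda^+\times\vlm$ with domain $\lambda^+$ has a subrelation with domain $\lambda^+$ that is $\Sigma_1$-definable with parameters over $H(\lambda^+)$.
\item Every subset of $\lambda^+$ is $\Delta_1$-definable with parameters over $H(\lambda^+)$.
\item The club filter on $\lambda^+$ is normal.
\end{enumerate}
\end{theorem*}

The proof starts from Laver's square roots and inverse limits of embeddings \cite{Laver}. They represent a least counterexample, together with its complement, by trees in a Prikry extension of the $\omega$-th iterate of $L(\vlm)$. This step is a form of the generic absoluteness theorem of Woodin and Cramer (see \cite{Woodin,Cramer17}), and we give a direct proof of the version we need. The new step is to take small pieces of these trees, which only concern boundedly many ordinals, and to stretch them by extender embeddings until they reach any given ordinal below $\lambda^+$. A stretched piece stays correct as long as the ultrapower is wellfounded, and that is a simple condition however complicated the original set was.

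Section~\ref{sec:background} fixes notation and states the results we quote. Section~\ref{sec:roots} constructs the trees, and Section~\ref{sec:coding} stretches them to prove Theorem~(B). In Section~\ref{sec:kunen} we prove an analogue of Kunen's theorem, from which Section~\ref{sec:measurable} derives Theorem~(A). Section~\ref{sec:questions} contains two questions.

\section{Background}\label{sec:background}

\subsection{The Axiom $I_0$}

We work in ZFC and fix $\lambda$ and $j$ witnessing $I_0$. Write $\LL=L(\vlm)$ and $H=H(\lambda^+)$. The facts recalled before Lemma~\ref{lem:LS} are standard; see \cite{Woodin,Dimonte}.

The cardinal $\lambda$ is a strong limit of cofinality $\omega$ and a limit of Woodin cardinals. The model $\LL$ satisfies $\mathrm{ZF}+\DC_\lambda$ and contains $H$, which is interpretable in $\vlm$. Throughout, $\lambda^{++}$ is computed in $\LL$. By Kunen's inconsistency theorem, a nontrivial elementary embedding $k:V_\lambda\to V_\lambda$ fixes no ordinal in $[\crit(k),\lambda)$.

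We may assume that $j$ is iterable. Thus $j_0=j$ and $j_{n+1}=j_n(j_n)$ are elementary embeddings of $\LL$ into itself, their critical points $\kappa_n$ increase to $\lambda$, and the direct limit $M$ of this system is transitive. We write $j_{m,n}$ and $j_{n,\omega}:\LL\to M$ for the maps of the system. Then $\crit(j_{n,\omega})=\kappa_n$ and $j_{n,\omega}(V_{\kappa_n})=V_\lambda$. The sequence $\vec\kappa=\langle\kappa_n:n<\omega\rangle$ is generic over $M$ for Prikry forcing at $\lambda$. Put
\[
\lambda^*=j_{0,\omega}(\lambda),\qquad M^*=M[\vec\kappa].
\]

\begin{lemma}\label{lem:LS}
Let $\mathfrak A\in M^*$ be a structure in a finite language, and let $Y\in M$ be a subset of $\mathfrak A$ with $|Y|^M<\lambda^*$. Then in $M^*$ there is a wellorderable elementary substructure of $\mathfrak A$ of size less than $\lambda^*$ that includes $Y$.
\end{lemma}

\begin{proof}
The model $M$ satisfies $\DC_{\lambda^*}$. So for large $\alpha$ it has an $X\prec V_\alpha^M$ of size less than $\lambda^*$ that contains a name for $\mathfrak A$, the forcing, every condition, and every member of $Y$. Take the elements of $\mathfrak A$ that have names in $X$.
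\end{proof}

\subsection{Definable Sets and Trees}

By $\Sigma_1$ we mean $\Sigma_1$-definable with parameters over $H$. A subset of $\vlm$ is \emph{analytic} if it is $\Sigma^1_1$ over $V_\lambda$ in a parameter from $\vlm$. Let $\WO$ be the set of reflexive wellorders of subsets of $\lambda$. We use the boundedness lemma for strong limit cardinals of countable cofinality; see \cite{DMR}.

\begin{theorem}[Boundedness]\label{thm:bounded}
The order types of the members of an analytic subset of $\WO$ are bounded below $\lambda^+$.
\end{theorem}

A \emph{labeled tree} is a tree $T$ of finite sequences in which each node of length $n+1$ carries a subset of $V_{\kappa_n}$, its \emph{label}. We require that the label of any extension of that node, intersected with $V_{\kappa_n}$, gives back this label. The label of an infinite branch is the union of the labels along it. We write $p[T]$ for the set of labels of infinite branches, always computed in $V$. Pairs of subsets of $V_\lambda$ are coded by $y\oplus z=(\{0\}\times y)\cup(\{1\}\times z)$.

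We also need a theorem of Woodin on ordinary trees. It is \cite[Theorem 1.5.12]{Larson}, applied after collapsing $Y$.

\begin{theorem}[Woodin]\label{thm:wh}
Let $\delta$ be a Woodin cardinal, let $Y\in V_\delta$, and let $S$ be a tree on $Y\times\delta$. Then some $\mathbb Q\in V_\delta$ forces that $S$ is weakly homogeneous. That is, in the extension there is a countable set $\mathcal U$ of countably complete ultrafilters such that, for every $x$ in the projection of $S$, there is a tower $\langle U_d:d\ge1\rangle$ from $\mathcal U$ with wellfounded direct limit and with $S_{x\rest d}\in U_d$ for all $d$.
\end{theorem}

Here $S_s=\{\vec\eta:(s,\vec\eta)\in S\}$, and a \emph{tower} is a sequence of ultrafilters on successive finite powers of a set, each projecting to the previous one. We write $i_U$ for the ultrapower map of $U$, and $i_{UU'}$ for the natural map between the ultrapowers when $U'$ projects to $U$.

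\subsection{Extender Embeddings}

\begin{dfn}
An \emph{extender embedding} is an elementary $\tau:V\to N$, with $N$ transitive and $|\tau(V_\lambda)|=\lambda$, such that every element of $N$ has the form $\tau(F)(a)$ with $a\in\tau(V_\lambda)$. For $\beta<\lambda$, it is \emph{supported on $V_\beta$} if we can always take $a\in\tau(V_\beta)$.
\end{dfn}

In the supported case, the size condition follows from $|\tau(V_\beta)|\le\lambda$ by counting functions. An extender embedding $\tau$ is the ultrapower by the extender derived from $\tau\rest V_\lambda$. This restriction belongs to $H$, and we identify $\tau$ with it.

Since $\tau(x)=\bigcup_n\tau(x\cap V_{\kappa_n})$ for $x\subseteq V_\lambda$, the map $\tau\rest H$ takes $H$ into $H$ and is $\Sigma_1$, uniformly in $\tau$. By $\DC_\lambda$, we can also form the ultrapower of $\LL$ by the same extender inside $\LL$. This gives an elementary embedding that agrees with $\tau$ on $H$.

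Illfoundedness of an extender ultrapower is witnessed by countably many ordinal-valued functions. After collapsing the union of their ranges, these functions lie in $H$, and in $V_\lambda$ if the support is some $V_\beta$ with $\beta<\lambda$. This has three consequences. The set of extender embeddings is definable over $H$. The set of those supported on some $V_\beta$ is $\Sigma_1$. Finally, $j_{0,\omega}\rest V_\lambda$ gives an extender embedding, which we call $\tau_j$; it agrees with $j_{0,\omega}$ on $H$.

\section{Square Roots and Trees}\label{sec:roots}

\begin{dfn}
A set $A\subseteq\vlm$ is \emph{captured} if there are labeled trees $T,T'\in M^*$ with $p[T]=A$ and $p[T']=\vlm\setminus A$.
\end{dfn}

The goal of this section is the following basis theorem.

\begin{theorem}\label{thm:basis}
Let $\psi$ be a first-order sentence. If $(\vlm,\in,A)\models\psi$ for some $A\in\LL$, then this holds for some captured $A\in\LL$.
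\end{theorem}

Fix such a $\psi$, and call the sets satisfying it \emph{solutions}. Let $\Ncal$ be the least admissible level $L_\theta(\vlm)$ that contains a solution, with a constant symbol for $\vlm$.

The elements of $\Ncal$ definable from members of $\vlm$ form an elementary substructure, since ordinal parameters can be minimized. By the minimality of $\theta$, this substructure collapses to $\Ncal$. So every element of $\Ncal$ is definable from a member of $\vlm$. Hence an elementary embedding of $\Ncal$ into itself is determined by its restriction to $V_\lambda$ and belongs to $\LL$.

\begin{dfn}
Let $\Ecal_0$ be the set of elementary $k:\Ncal\to\Ncal$ with $\crit(k)<\lambda$. Let $\Ecal_{n+1}$ be the set of $k\in\Ecal_n$ such that for all $a,b\in\Ncal$ and $\nu<\crit(k)$ there is $l\in\Ecal_n$ with
\[
\nu<\crit(l)<\crit(k),\qquad l(a)=k(a),\qquad b\in\rng l.
\]
\end{dfn}

The next lemma is Laver's square root argument \cite{Laver}. See also \cite{CHMT} for the formulation with prescribed values and prescribed elements of the range.

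\begin{lemma}\label{lem:roots}
For all $m$ and $n$, $j_m\rest\Ncal\in\Ecal_n$.
\end{lemma}

\begin{proof}
Put $k=j_m$. Both $\Ncal$ and $\Ecal_n$ are definable in $\LL$ from $\lambda$, so $k$ fixes them. This gives the case $n=0$. Suppose $k\rest\Ncal\in\Ecal_n$, and let $a,b,\nu$ be given. Then $l=k\rest\Ncal$ satisfies $k(\nu)<\crit(l)<k(\kappa_m)$, $l(k(a))=k(k(a))$, and $k(b)\in\rng l$. Pull back the existence of such an $l\in\Ecal_n$ by $k$.
\end{proof}

\subsection{Inverse Limits}

Fix infinite cardinals $\nu_0<\nu_1<\cdots$ below $\lambda$, with supremum $\bar\lambda\le\lambda$.

\begin{dfn}
An \emph{$m$-system} is a sequence $\langle l_n:n\ge m\rangle$ with $l_n\in\Ecal_{n-m}$ and $\nu_n<\crit(l_n)\le\nu_{n+1}$. A \emph{thread} for it is a sequence $\langle a_n:n\ge m\rangle$ from $\Ncal$ with $a_n=l_n(a_{n+1})$. The \emph{limit} of a thread in $\vlm$ is the set $\bar a\subseteq V_{\bar\lambda}$ with $\bar a\cap V_{\nu_n}=a_n\cap V_{\nu_n}$ for all $n\ge m$.
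\end{dfn}

\begin{lemma}\label{lem:threads}
For any $m$-system, taking limits is a bijection from the threads in $\vlm$ onto $V_{\bar\lambda+1}$. Moreover, $a_m\in b_m$ if and only if $\bar a\in\bar b$.
\end{lemma}

\begin{proof}
Write $l_{r,n}=l_r\circ\cdots\circ l_{n-1}$, and let $\lambda_r=\sup_{n\ge r}l_{r,n}(\nu_n)$. Then $\bar\lambda\le\lambda_r\le\lambda$ and $\lambda_r=l_r(\lambda_{r+1})$. So the $\lambda_r$ are nonincreasing, and for large $r$ the ordinal $\lambda_r$ is a fixed point of $l_r$ above its critical point. Hence every $\lambda_r$ equals $\lambda$. It follows that a thread is recovered from its limit by
\begin{equation}\label{eq:thread}
a_r=\bigcup_{n\ge r}l_{r,n}(\bar a\cap V_{\nu_n}).
\end{equation}
Conversely, for any $\bar a\subseteq V_{\bar\lambda}$ this formula defines a thread with limit $\bar a$.

Suppose $a_m\in b_m$. Then the ranks of the $a_n$ are below $\lambda$ and nonincreasing. For large $n$ the rank of $a_{n+1}$ is therefore fixed by $l_n$, and so lies below $\crit(l_n)$. Thus $\bar a=a_n\in b_n\cap V_{\nu_n}$ for large $n$, and $\bar a\in\bar b$. Conversely, if $\bar a\in\bar b$, then \eqref{eq:thread} gives $a_n=\bar a\in b_n$ for large $n$, and so $a_m\in b_m$.
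\end{proof}

The next proposition is a case of inverse limit reflection. The device of taking roots only along a tail of the system comes from the limit roots of Cramer \cite{Cramer15}.

\begin{prop}\label{prop:limit}
Suppose a $0$-system is given. Then there is a least admissible level $\bar\Ncal$ of $L(V_{\bar\lambda+1})$ containing a solution of $\psi$ over $V_{\bar\lambda+1}$. For every finite tuple $w$ of threads in $\vlm$ and every formula $\varphi$,
\[
\Ncal\models\varphi(w_0)\iff\bar\Ncal\models\varphi(\bar w).
\]
\end{prop}

\begin{proof}
Suppose we have an $m$-system $\langle l_n\rangle$, finitely many threads for it, and $b\in\Ncal$. Put $b_{m+1}=b$. For $n\ge m+1$, recursively choose $l'_n\in\Ecal_{n-m-1}$ such that $\nu_n<\crit(l'_n)<\crit(l_n)$, $b_n\in\rng l'_n$, and $l'_n$ agrees with $l_n$ on the terms with index $n+1$ of the given threads. Then put $b_{n+1}=(l'_n)^{-1}(b_n)$. The result is an $(m+1)$-system with a thread starting at $b$. The tails of the old threads are still threads for it, and those in $\vlm$ keep their limits.

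Now work in a generic extension in which $V_{\bar\lambda+1}$ is countable. Starting from the given system and $w$, repeat this step $\omega$ times, keeping a growing finite list of threads. Each stage belongs to $V$. By Lemma~\ref{lem:threads}, we can arrange that every member of the $V_{\bar\lambda+1}$ of $V$ is the limit of a listed thread.

For listed threads $\vec a$, the truth value of $\Ncal\models\varphi(\vec a_n)$ is the same for all large $n$. By choosing the elements $b$ suitably, we can also arrange that every existential statement true in this sense has a listed witness.

Identify threads that are eventually equal. The listed threads then form a structure in which $\varphi(\vec a)$ holds exactly when $\Ncal\models\varphi(\vec a_n)$ for large $n$. The ranks along a thread are nonincreasing, and their eventual value is strictly increasing along the membership relation of the structure. So the structure is wellfounded.

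By Lemma~\ref{lem:threads}, its transitive collapse sends each thread in $\vlm$ to its limit, and interprets the constant symbol as $V_{\bar\lambda+1}$. The collapse is elementarily equivalent to $\Ncal$. By condensation it is an admissible level of $L(V_{\bar\lambda+1})$, and it is the first one to contain a solution.
\end{proof}

\subsection{Trees in the Iterate}

\begin{lemma}\label{lem:trees}
For every formula $\varphi$, the set $\{w\in\vlm:\Ncal\models\varphi(w)\}$ is captured.
\end{lemma}

\begin{proof}
Let $T_\varphi\in\LL$ be the tree of sequences $\langle(k_r,w_r):r\le n\rangle$ such that $k_r\in\Ecal_r$, the critical points of the $k_r$ strictly increase, $w_r\in\vlm$, $\Ncal\models\varphi(w_0)$, and $w_r=k_r(w_{r+1})$ for $r<n$. The \emph{trace} of such a node is the sequence of pairs $(\crit(k_r),w_r\cap V_{\crit(k_r)})$.

An infinite branch is a $0$-system with a thread, for $\nu_0=\omega$ and $\nu_{r+1}=\crit(k_r)$. Its trace determines $\bar\lambda$ and $\bar w$. By Proposition~\ref{prop:limit}, a branch of $T_\varphi$ and a branch of $T_{\neg\varphi}$ cannot have the same trace. So the tree of pairs of nodes with equal traces has a rank function in $\LL$. Applying $j_{0,\omega}$ to this function shows that branches of $j_{0,\omega}(T_\varphi)$ and $j_{0,\omega}(T_{\neg\varphi})$ cannot have the same trace, even in $V$.

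Let $T^*_\varphi\in M^*$ consist of the nodes of $j_{0,\omega}(T_\varphi)$ with $\crit(k_r)=\kappa_r$ for all $r\le n$, labeled by $w_n\cap V_{\kappa_n}$. Then $p[T^*_\varphi]$ and $p[T^*_{\neg\varphi}]$ are disjoint. Suppose $\Ncal\models\varphi(w)$, and put
\[
w_n=j_{n,\omega}(w),\qquad k_n=j_{n+1,\omega}(j_n\rest\Ncal).
\]
Then $\crit(k_n)=\kappa_n$, $k_n(w_{n+1})=j_{n+1,\omega}(j_n(w))=w_n$, and $w_n\cap V_{\kappa_n}=w\cap V_{\kappa_n}$. By Lemma~\ref{lem:roots}, $k_n\in j_{0,\omega}(\Ecal_n)$. So we have a branch of $T^*_\varphi$ with label $w$. The same argument applies to $\neg\varphi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:basis}]
Choose a formula $\varphi$ such that, for some $x\in\vlm$, the set $A_x=\{z:\Ncal\models\varphi(x\oplus z)\}$ is a solution. Let $\chi(x)$ say that $A_x$ is a solution.

The tree $T^*_\chi$ has a branch in $V$, so in $M^*$ it has a nonempty subtree without terminal nodes. By Lemma~\ref{lem:LS} it has a wellorderable such subtree, and hence a branch in $M^*$. Let $x\in M^*$ be the label of this branch. Then $A_x$ is a solution. To capture it, restrict $T^*_\varphi$ and $T^*_{\neg\varphi}$ to the nodes with labels of the form $(x\cap V_{\kappa_n})\oplus z$, and relabel these nodes by $z$.
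\end{proof}

\section{Stretching and the Coding Theorem}\label{sec:coding}

\subsection{Stretches}

\begin{dfn}
Let $\nu<\lambda$ be an infinite cardinal. A \emph{$\nu$-stretch} is an extender embedding $i:V\to N$, supported on some $V_\beta$ with $\beta<\lambda$, such that $i\rest\nu$ is the identity and every subset of $\lambda^+$ of size less than $\nu$ is a countable union of elements of $N$.
\end{dfn}

This notion is definable over $H$.

\begin{lemma}\label{lem:exist}
If $\nu<\kappa_m$, then there is $\beta$ with $\nu<\beta=|V_\beta|<\kappa_m$ such that the ordinals $i(\beta)$, for $\nu$-stretches $i$ supported on $V_\beta$, are unbounded in $\lambda^+$.
\end{lemma}

\begin{proof}
Use Section~\ref{sec:roots} with $\psi$ a tautology. Given $y\in\WO$, put $y_0=y$ and $\nu_0=\nu$. By Lemma~\ref{lem:roots}, recursively choose $l_n\in\Ecal_n$ with $\nu_n<\crit(l_n)<\kappa_m$ and $y_n\in\rng l_n$. Put $\nu_{n+1}=\crit(l_n)$ and $y_{n+1}=l_n^{-1}(y_n)$. This is a $0$-system with $\bar\lambda<\kappa_m$.

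By Proposition~\ref{prop:limit}, the map $K(\bar a)=a_0$ is an elementary embedding of $V_{\bar\lambda+1}$ into $\vlm$. It is the identity on $\nu$ and has $y$ in its range. It extends to an elementary embedding $K:H(\bar\lambda^+)\to H$.

Let $i:V\to N$ be the ultrapower derived from $K$, formed from pairs $(F,a)$ with $F:V_{\bar\lambda}\to V$ and $a\in V_\lambda$. For $F\in H(\bar\lambda^+)$, the map $[F,a]\mapsto K(F)(a)$ preserves membership and equality, so $N$ is wellfounded. Every nonempty element of $H(\bar\lambda^+)$ is the range of such an $F$, so $i$ agrees with $K$ on $H(\bar\lambda^+)$. In particular $i(V_{\bar\lambda})=V_\lambda$ and $i(\bar\lambda^+)>\otp(y)$.

Consider a set $\{i(F_\alpha)(a_\alpha):\alpha<\mu\}$ with $\mu<\nu$. The sequence $\langle i(F_\alpha):\alpha<\mu\rangle$ belongs to $N$. For each $n$, so does the restriction of $\alpha\mapsto a_\alpha$ to $\{\alpha:a_\alpha\in V_{\kappa_n}\}$, since it lies in $V_\lambda$. Thus the set is a countable union of elements of $N$, and $i$ is a $\nu$-stretch.

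Let $\beta$ be least above $\bar\lambda$ with $|V_\beta|=\beta$. Then $\beta<\kappa_m$ and $i(\beta)>\otp(y)$. As $\lambda^+$ is regular, one value of $\beta$ occurs for unboundedly many order types.
\end{proof}

\subsection{Stretching a Captured Relation}

Call $R\subseteq\lambda^+\times\vlm$ \emph{total} if its domain is $\lambda^+$, and put
\[
A_R=\{y\oplus z:y\in\WO\text{ and }(\otp(y),z)\in R\}.
\]

\begin{prop}\label{prop:stretch}
Suppose that $R$ is total and $A_R$ is captured.
\begin{enumerate}
\item[(a)] $R$ has a total $\Sigma_1$ subrelation.
\item[(b)] Suppose also that $\rng R\subseteq\WO$. If $i$ is a $\kappa_1$-stretch and $\xi<i(\lambda)$, then there is $z$ with $(\xi,z)\in R$ and $\otp(z)<\tau_j(i(\lambda))$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $T$ and $T'$ capture $A_R$. For the first three steps fix $n<\omega$, and put
\[
\delta=j_{0,\omega}(\kappa_n),\qquad P=j_{0,\omega}(P_{\kappa_0}(\kappa_n))=(P_\lambda(\delta))^M.
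\]

\emph{Step 1: small pieces of $T$.} For $\xi<\delta$, let $\mathbb P_\xi\in M^*$ be the set of pairs $(t,h)$, where $t\in T$ has a label $y_t\oplus z_t$ and $h\in M$ is an isomorphism of $y_t$ onto a subset of $\xi$. Say that $(t',h')$ \emph{extends} $(t,h)$ if $t'$ properly extends $t$ and $h'\supseteq h$. Call a set $\mathbb S\subseteq\mathbb P_\xi$ \emph{rich} if it is nonempty and, for every $\sigma\in P$, every member of $\mathbb S$ has an extension $(t,h)\in\mathbb S$ with $\sigma\cap\xi\subseteq\rng h$.

We first find a rich set in $V$. Let $a_m=j_{m,\omega}[j_{0,m}(\kappa_n)]$. These sets increase with $m$, have order type less than $\lambda$, and have union $\delta$. Each belongs to $M$, because for large $r$ it equals $j_{r,\omega}(j_{m,r}[j_{0,m}(\kappa_n)])$. Each $\sigma\in P$ has the form $j_{m,\omega}(\sigma')$ with $|\sigma'|<\kappa_m$, and then $\sigma\subseteq a_m$.

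Concatenate the increasing enumerations of $a_0,\ a_1\setminus a_0,\ a_2\setminus a_1,\ldots$. This gives a bijection $c:\lambda\to\delta$ whose proper initial segments belong to $M$. Let $y\in\WO$ be the order that $c$ induces on $c^{-1}[\xi]$. Choose $z$ with $(\xi,z)\in R$ and a branch of $T$ with label $y\oplus z$. Pairing its node of length $m+1$ with $c\rest(\kappa_m\cap c^{-1}[\xi])$, for each $m$, gives a rich set.

Now work in $M^*$. Starting from $\mathbb P_\xi$, repeatedly discard the elements that, for some $\sigma\in P$, have no extension of the required kind among those remaining. Take intersections at limit stages. No element of the rich set just found is ever discarded, so the process ends with a rich set.

This construction is uniform in $\xi$. Apply Lemma~\ref{lem:LS} with $Y=\delta\cup P$ to the resulting sequence. We obtain in $M^*$ a sequence $\vec{\mathbb S}=\langle\mathbb S_\xi:\xi<\delta\rangle$ of rich sets whose union is wellorderable of size less than $\lambda^*$.

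\smallskip
\emph{Step 2: stretched pieces are correct.} Let $i$ be any extender embedding that is supported on some $V_\beta$ and is the identity on $\kappa_1$. Then $e=j_{0,\omega}(i)$ defines in $M$ an elementary embedding $e:M\to N$ with $N$ transitive. We have $e(j_{0,\omega}(x))=j_{0,\omega}(i(x))$ for $x\in H$. The map $e$ is the identity on $j_{0,\omega}(V_{\kappa_1})$, which contains the Prikry forcing. So it lifts to an elementary embedding $e:M^*\to N[\vec\kappa]$.

Since $e$ fixes all labels, $p[T']\subseteq p[e(T')]$. The tree of pairs of nodes of $T$ and $T'$ with equal lengths and labels has a rank function in $M^*$. Applying $e$ to it shows that $p[e(T)]\cap p[e(T')]=\emptyset$. Therefore $p[e(T)]\subseteq A_R$.

For $\xi<e(\delta)$, call a sequence $\langle(t_m,h_m):m<\omega\rangle$ from $e(\vec{\mathbb S})_\xi$ a \emph{covering chain} if each term extends the previous one and $\bigcup_m\rng h_m=\xi$. Such a chain determines a branch of $e(T)$, with a label $y\oplus z\in A_R$. We call $z$ its \emph{value}. As $\bigcup_m h_m$ is an isomorphism of $y$ onto $\xi$, we have $(\xi,z)\in R$.

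\smallskip
\emph{Step 3: covering chains exist.} Suppose now that $i$ is a $\kappa_1$-stretch. Put $\zeta=i(\kappa_n)$ and $\mathcal P=i(P_{\kappa_0}(\kappa_n))$, so that $e(\delta)=j_{0,\omega}(\zeta)$ and $e(P)=j_{0,\omega}(\mathcal P)$.

Every subset of $\zeta$ of size less than $\kappa_0$ is a countable union of members of $\mathcal P$. By elementarity, every $b\subseteq j_{0,m}(\zeta)$ with $|b|<\kappa_m$ is a countable union of members of $j_{0,m}(\mathcal P)$. So $j_{m,\omega}[b]$ is covered by countably many members of $e(P)$.

Each $j_{0,r}(\zeta)$ is a countable union of sets $b'$ of size less than $\lambda$. For large $m$, the set $b=j_{r,m}[b']$ has size less than $\kappa_m$, and $j_{m,\omega}[b]=j_{r,\omega}[b']$. Hence $e(\delta)$ is a countable union of members of $e(P)$. By the richness of $e(\vec{\mathbb S})_\xi$ with respect to $e(P)$, there is in $V$ a covering chain for every $\xi<e(\delta)$.

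\smallskip
\emph{Proof of (a).} Let $R'$ be the set of $(\xi,z)$ such that, for some $n$ and some $i$ as in Step 2, $z$ is the value of a covering chain for $\xi$. Then $R'\subseteq R$ by Step 2. It is total by Step 3 and Lemma~\ref{lem:exist}, since $e(\delta)\ge i(\kappa_n)$.

To compute its complexity, replace each $\vec{\mathbb S}$ by an isomorphic copy in $V_{\lambda^*}^M[\vec\kappa]$ that retains the labels and the maps $h$. Fix a name for this copy in $V^M_{\lambda^*}$. The sequence of these names, indexed by $n$, belongs to $H$. The image of the copy under $e$ is obtained by applying $\tau_j(i\rest V_\lambda)$ to its name and evaluating by the filter of $\vec\kappa$. This operation is $\Sigma_1$, as is the condition on $i$. So $R'$ is $\Sigma_1$.

\smallskip
\emph{Proof of (b).} Choose $n$ with $\xi<i(\kappa_n)$. In $M^*$, consider the triples $(\eta,s,\alpha)$ with $s=(t,h)\in\mathbb S_\eta$ and $\alpha$ in the field of $z_t$. Put $(\eta,s',\alpha')$ below $(\eta,s,\alpha)$ if $s'=(t',h')$ extends $s$ and $\alpha'$ strictly precedes $\alpha$ in $z_{t'}$.

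This relation is wellfounded, because $z\in\WO$ whenever $y\oplus z\in p[T]$. It has size less than $\lambda^*$, and so rank less than $\lambda^*$. Its image under $e$ therefore has rank less than $e(\lambda^*)=\tau_j(i(\lambda))$.

Let $z$ be the value of a covering chain $\langle s_m\rangle$ for $\xi$. By induction along $z$, every triple $(\xi,s_m,\alpha)$ has rank at least the position of $\alpha$ in $z$. Hence $\otp(z)<\tau_j(i(\lambda))$.
\end{proof}

\subsection{Coding, Domination, and Normality}

\begin{theorem}\label{thm:coding}
Every total $R\in\LL$ has a total $\Sigma_1$ subrelation.
\end{theorem}

\begin{proof}
A first-order sentence about $(\vlm,\in,A)$ expresses that $A=A_R$ for a counterexample $R$. By Theorem~\ref{thm:basis}, if there is a counterexample then there is one with $A_R$ captured. This contradicts Proposition~\ref{prop:stretch}(a).
\end{proof}

For infinite cardinals $\nu<\lambda$ and for $\xi<\lambda^+$, let
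\[
g_\nu(\xi)=\min\{i(\lambda):i\text{ is a $\nu$-stretch and }i(\lambda)>\xi\},\qquad g(\xi)=\sup_{\nu<\lambda}g_\nu(\xi).
\]
By Lemma~\ref{lem:exist}, $g$ is a function from $\lambda^+$ to $\lambda^+$. It is definable over $H$ without parameters.

\begin{theorem}\label{thm:dom}
For every $f:\lambda^+\to\lambda^+$ in $\LL$ there is an extender embedding $\tau$ such that $f(\xi)\le\tau(g(\xi))$ for all $\xi<\lambda^+$.
\end{theorem}

\begin{proof}
Associate to $f$ the relation $R=\{(\xi,z):z\in\WO,\ \otp(z)=f(\xi)\}$. As before, if there is a counterexample then there is one with $A_R$ captured. But for that $f$, Proposition~\ref{prop:stretch}(b) gives $f(\xi)<\tau_j(g_{\kappa_1}(\xi))\le\tau_j(g(\xi))$ for all $\xi$.
\end{proof}

\begin{cor}\label{cor:clubs}
In $\LL$, let $\langle\mathcal C_\xi:\xi<\lambda^+\rangle$ be a sequence of nonempty sets of clubs in $\lambda^+$. Then there is a sequence of clubs $\langle D_\xi:\xi<\lambda^+\rangle\in\LL$ such that each $D_\xi$ is contained in a member of $\mathcal C_\xi$.
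\end{cor}

\begin{proof}
A \emph{code} for an extender embedding $\tau$ is an element of $\vlm$ that gives a copy of $(\tau(V_\lambda),\in)$ with universe $\lambda$, together with the map from $V_\lambda$ into this copy induced by $\tau$. Put $(\xi,z)\in R$ if $z$ codes some $\tau$ such that, for some $C\in\mathcal C_\xi$,
\[
\min(C\setminus(\zeta+1))\le\tau(g(\zeta))\quad\text{for all }\zeta<\lambda^+.
\]
By Theorem~\ref{thm:dom}, $R$ is total. Let the $\Sigma_1$ formula $\varphi(\xi,z,p)$ define a total subrelation.

For $\alpha<\lambda^+$, let $Q_{\xi,\alpha}$ be the set of $z$ such that $\varphi(\xi,z,p)$ holds in some transitive $X\in H$ with $V_\lambda\cup\{\xi,z,p\}\subseteq X\subseteq V_\alpha$. This set is analytic in codes for $\xi$, $\alpha$, and $p$. Indeed, we can quantify over a copy of $X$ with universe $\lambda$, whose wellfoundedness is witnessed by a rank function into the code for $\alpha$. Let $Q_\xi$ be the first nonempty $Q_{\xi,\alpha}$, and put
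\[
f_\xi(\zeta)=\sup\{\tau(g(\zeta)):\tau\text{ has a code in }Q_\xi\}.
\]

Fix $y\in\WO$ of order type $g(\zeta)$. From $y$ and a code for $\tau$ we can define over $V_\lambda$ a copy of $\tau(y)=\bigcup_{\beta<\lambda}\tau(y\cap V_\beta)$, which has order type $\tau(g(\zeta))$. As the code ranges over $Q_\xi$, these copies form an analytic subset of $\WO$. So $f_\xi(\zeta)<\lambda^+$ by Theorem~\ref{thm:bounded}.

The sequence $\langle f_\xi:\xi<\lambda^+\rangle$ belongs to $\LL$. Let $D_\xi$ be the set of limit ordinals closed under $f_\xi$.
\end{proof}

\begin{proof}[Proof of Theorem (B)]
Part (1) is Theorem~\ref{thm:coding}. For (2), apply (1) to the graph of a characteristic function. For (3), suppose that each $A_\xi$, for $\xi<\lambda^+$, contains a club. Corollary~\ref{cor:clubs} gives a sequence of clubs $D_\xi\subseteq A_\xi$. Their diagonal intersection is a club contained in the diagonal intersection of the $A_\xi$.
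\end{proof}

\section{Kunen Trees}\label{sec:kunen}

For a wellorder $w$ of $\lambda^+$, let $f_w(\gamma)$ be the order type of the restriction $w\rest\gamma$ of $w$ to $\gamma$. In this section, \emph{almost all $\gamma$} means all $\gamma$ of cofinality $\omega$ in some club of $\lambda^+$ that belongs to $\LL$.

\begin{dfn}
A function $f:\lambda^+\to\mathrm{Ord}$ in $\LL$ is \emph{tame} if there is a wellorder $w\in\LL$ of $\lambda^+$ with $f(\gamma)\le f_w(\gamma)$ for almost all $\gamma$.
\end{dfn}

\begin{theorem}\label{thm:tame}
Every $f:\lambda^+\to\lambda^+$ in $\LL$ is tame.
\end{theorem}

We need two closure properties of tame functions and a way to compose stretches.

\begin{lemma}\label{lem:easy}
If $\langle f_\beta:\beta<\lambda\rangle\in\LL$ is a sequence of tame functions, then $\sup_\beta(f_\beta+1)$ is tame. If $f:\lambda^+\to\lambda^+$ is tame and $\tau$ is an extender embedding, then $\tau\circ f$ is tame.
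\end{lemma}

\begin{proof}
For the first statement, use $\DC_\lambda$ to choose witnessing wellorders and clubs. Form the ordered sum of the wellorders on $\lambda\times\lambda^+$, and copy it to $\lambda^+$ by $(\beta,\zeta)\mapsto\lambda\cdot\zeta+\beta$.

For the second, let $w$ witness that $f$ is tame. Then $\tau(w)=\bigcup_{\gamma<\lambda^+}\tau(w\rest\gamma)$ is a wellorder of $\lambda^+$ in $\LL$. Almost all $\gamma$ are fixed by $\tau$, and for these $\tau(f_w(\gamma))=f_{\tau(w)}(\gamma)$.
\end{proof}

In the next lemma the supremum ranges over a set of embeddings that need not be wellorderable in $\LL$. We use the Martin--Solovay construction to replace the embeddings by finite sequences of ordinals.

\begin{lemma}\label{lem:sup}
Let $w\in\LL$ be a wellorder of $\lambda^+$, and let $\beta<\lambda$. Then the function
\[
\gamma\mapsto\sup\{i(f_w(\gamma)):i\text{ is an extender embedding supported on }V_\beta,\ i(\lambda)<\gamma\}
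\]
is tame.
\end{lemma}

\begin{proof}
Let $Y$ be the set of countably complete ultrafilters on the sets $(V_\beta)^n$, for $n\ge1$. Fix a Woodin cardinal $\delta<\lambda$ with $Y\in V_\delta$. Let $S$ be the tree of pairs $(\langle\mu_1,\ldots,\mu_n\rangle,\langle\eta_1,\ldots,\eta_n\rangle)$ in which the $\mu_r$ form a finite tower from $Y$, each $\eta_r$ is less than $\delta$, and $\eta_{r+1}<i_{\mu_r\mu_{r+1}}(\eta_r)$.

Take $\mathbb Q$ from Theorem~\ref{thm:wh}, let $G\subseteq\mathbb Q$ be generic, and enumerate $\mathcal U$ as $U^0,U^1,\ldots$. Below, ultrapowers by members of $Y$ are ultrapowers of $V$, and ultrapowers by members of $\mathcal U$ are ultrapowers of $V[G]$. All these maps take $\lambda^+$ into itself, since $\lambda$ is a strong limit of cofinality $\omega$ in both models. Their restrictions to $\lambda^+$, and those of the maps between the ultrapowers, can be computed uniformly in $\LL[G]$.

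Note that in $V[G]$, every infinite tower from $Y$ with illfounded direct limit lies in the projection of $S$. Indeed, the countably many functions witnessing illfoundedness are covered by a set in $V$ of fewer than $\delta$ functions. Collapsing the union of their ranges gives witnesses with values in $\delta$, and $i_\mu(\delta)=\delta$ for $\mu\in Y$.

\smallskip
\emph{The tree.} For a finite tower $s=\langle\mu_1,\ldots,\mu_n\rangle$, say that $q<n$ is \emph{active} if $S_{s\rest d}\in U^q$ for some $d$ with $1\le d\le n$. This $d$ is determined by $U^q$. Let $\Wcal$ be the tree of triples $(s,\langle\zeta_1,\ldots,\zeta_n\rangle,b)$, ordered by extension in all coordinates, such that:
\begin{enumerate}
\item[(i)] each $\zeta_r$ is less than $\lambda^+$, and $\zeta_{r+1}$ strictly precedes $i_{\mu_r\mu_{r+1}}(\zeta_r)$ in the wellorder $i_{\mu_{r+1}}(w)$;
\item[(ii)] $b$ assigns an ordinal below $\lambda^+$ to each active $q$, and $b(q')<i_{U^qU^{q'}}(b(q))$ whenever $q,q'$ are active and $U^{q'}$ properly projects to $U^q$.
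\end{enumerate}
Then $\Wcal\in\LL[G]$.

Suppose $\Wcal$ had an infinite branch. By (i), its tower from $Y$ is illfounded, and so lies in the projection of $S$. Weak homogeneity gives a corresponding wellfounded tower from $\mathcal U$. The index of each member of that tower is eventually active along the branch, so (ii) makes that tower illfounded. This contradiction shows that $\Wcal$ is wellfounded.

\smallskip
\emph{The bound.} Let $\gamma>\lambda$ have cofinality $\omega$ in $V$ and be closed under all $i_\mu$ and $i_U$, for $\mu\in Y$ and $U\in\mathcal U$. This holds for almost all $\gamma$, since $|\mathbb Q|<\lambda$ implies that every club of $\lambda^+$ in $\LL[G]$ contains one in $\LL$. Let $\Wcal_\gamma$ consist of the nodes in which the $\zeta_r$ and the values of $b$ are below $\gamma$.

Let $i\in V$ be supported on $V_\beta$, with $i(\lambda)<\gamma$. For each $u<i(\gamma)$, fix a representation $u=i(F_u)(a_u)$ with $a_u\in i(V_\beta)$. Suppose that $u_1,\ldots,u_n$ is strictly descending in $i(w\rest\gamma)$. Let $\mu_r$ be the ultrafilter derived from $i$ using $(a_{u_1},\ldots,a_{u_r})$, and let $\pi_r$ be the factor map. Thus $\pi_r\circ i_{\mu_r}=i$ and $\pi_r=\pi_{r+1}\circ i_{\mu_r\mu_{r+1}}$. Put
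\[
\zeta_r=\pi_r^{-1}(u_r),\qquad b(q)=[\,(\eta_1,\ldots,\eta_d)\mapsto\pi_d(\eta_d)\,]_{U^q}.
\]

Condition (i) holds by the elementarity of $\pi_{r+1}$. Condition (ii) holds because $\pi_1(\eta_1)>\cdots>\pi_d(\eta_d)$ for all $\vec\eta\in S_{s\rest d}$. Also $\zeta_r<i_{\mu_r}(\gamma)=\gamma$ and $b(q)<i_{U^q}(i(\delta))<\gamma$. We have thus mapped the tree of descending sequences in $i(w\rest\gamma)$ into $\Wcal_\gamma$, preserving length and extension. So the rank of $\Wcal_\gamma$ is at least $i(f_w(\gamma))$.

\smallskip
\emph{Returning to $\LL$.} Let $\dot\rho\in\LL$ be a name for the rank function of $\Wcal$. Let $Z$ be the set of pairs $(p,t)$, where $p\in\mathbb Q$ and $t$ consists of a finite sequence from $Y$, a finite sequence from $\lambda^+$, and a finite partial function from $\omega$ to $\lambda^+$. Let $\phi(p,t)$ be the value that $p$ forces for $\dot\rho(t)$, or $0$ if there is none. Then $\phi\in\LL$.

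In $\LL$, identify $Z$ with $\lambda^+$ so that, for club many $\gamma$, the pairs whose ordinals from $\lambda^+$ lie below $\gamma$ correspond to $\gamma$. For such $\gamma$, the set $\phi[\gamma]$ contains the ranks in $\Wcal$ of all nodes of $\Wcal_\gamma$. So its order type is at least the rank of $\Wcal_\gamma$. Let $w'$ order $\lambda^+$ by comparing the pairs $(\phi(\alpha),\alpha)$ lexicographically. Then $w'\in\LL$ and $f_{w'}(\gamma)\ge\otp(\phi[\gamma])$, so $w'$ witnesses the lemma.
\end{proof}

\begin{lemma}\label{lem:compose}
Let $\nu_0<\nu_1<\cdots$ be infinite cardinals with supremum $\nu^*<\lambda$, and let $i_n$ be a $\nu_n$-stretch supported on $V_{\nu_{n+1}}$. Then there is a $\nu_0$-stretch $\pi=i_0\circ i_1\circ\cdots$ supported on $V_{\nu^*}$. It satisfies $\pi=i_0\circ(i_1\circ i_2\circ\cdots)$, and $\pi(\eta)\ge i_n(\eta)$ for all $n$ and all ordinals $\eta$.
\end{lemma}

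\begin{proof}
Let $\pi_n=i_0\circ\cdots\circ i_{n-1}:V\to N_n$. The maps $\pi_n(i_n):N_n\to N_{n+1}$ form a linear iteration of $V$ by countably complete extenders, so the direct limit $N$ is wellfounded. Let $\pi:V\to N$ be the limit map. Applying $i_0$ to the iteration for $\langle i_1,i_2,\ldots\rangle$ gives the present iteration from $N_1$ onwards, which proves the equation. Also $\pi(\eta)\ge\pi_{n+1}(\eta)\ge i_n(\eta)$.

By induction, each $\pi_n$ is an extender embedding supported on $V_{\nu^*}$. This passes to the countable direct limit.

Let $a\subseteq\lambda^+$ have size less than $\nu_0$. If $a$ is a countable union of elements of $N_n$, then the covering property of $\pi_n(i_n)$, applied in $N_n$ to each of them, shows that $a$ is a countable union of elements of $N_{n+1}$. So each $\pi_n$ is a $\nu_0$-stretch.

Finally, split $a$ into countably many sets, each the pointwise image of a subset of $\lambda^+$ under one of the maps $N_n\to N$. Split each of these subsets into countably many elements of $N_n$. Those have order type less than $\nu_0$, so their pointwise images are their images, and belong to $N$.
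\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
By Theorem~\ref{thm:dom} and Lemma~\ref{lem:easy}, it is enough to show that each $g_\nu$ is tame. Fix $m$ with $\nu<\kappa_m$. Put $\nu_0=\nu$, and let $\nu_{n+1}<\kappa_m$ be the ordinal $\beta$ that Lemma~\ref{lem:exist} gives for $\nu_n$. Then $\nu^*=\sup_n\nu_n$ is a singular cardinal below $\lambda$, and $|V_{\nu^*}|=\nu^*$.

Let $I_n^\gamma$ be the set of $\nu_n$-stretches $i$ supported on $V_{\nu_{n+1}}$ with $i(\lambda)<\gamma$. For $\beta\le\lambda$, put
\[
r_{n,\beta}(\gamma)=\sup\{(i_n\circ i_{n+1}\circ\cdots)(\beta):i_k\in I_k^\gamma\text{ for all }k\ge n\}.
\]
These functions are uniformly definable over $H$.

For almost all $\gamma$ and for every $n$, the ordinals $i(\nu_{n+1})$ with $i\in I^\gamma_n$ are cofinal in $\gamma$. Since $\cf(\gamma)=\omega$, we can then choose $i_n\in I_n^\gamma$ with $\sup_n i_n(\nu_{n+1})=\gamma$. Their composition $\pi$ is a $\nu$-stretch with $\pi(\lambda)>\pi(\nu^*)\ge\gamma$. Hence
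\[
g_\nu(\gamma)\le r_{0,\lambda}(\gamma)\quad\text{for almost all }\gamma.
\]

We show by induction on $\beta\le\lambda$ that $r_{n,\beta}$ is tame for every $n$. The case $\beta=0$ is trivial, and $r_{n,\beta+1}\le r_{n,\beta}+1$.

Let $\beta$ be a limit ordinal. Since $\nu^*$ is singular, for all large $n$ we have $\cf(\beta)<\nu_n$ or $\cf(\beta)>\nu^*$. In either case, every $\nu_n$-stretch supported on $V_{\nu^*}$ is continuous at $\beta$. So for these $n$ we have $r_{n,\beta}\le\sup_{\beta'<\beta}r_{n,\beta'}$, which is tame by Lemma~\ref{lem:easy}. For the remaining $n$, Lemma~\ref{lem:compose} gives
\[
r_{n,\beta}(\gamma)\le\sup\{i(r_{n+1,\beta}(\gamma)):i\in I^\gamma_n\}.
\]
By Lemma~\ref{lem:sup}, tameness passes from $r_{n+1,\beta}$ to $r_{n,\beta}$. Finitely many such steps complete the induction.
\end{proof}

\section{A Measure on $\lambda^{++}$}\label{sec:measurable}

The following lemma is Woodin's argument for the measurability of $\lambda^+$ (see \cite{Woodin,Dimonte}), stated for an arbitrary filter.

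\begin{lemma}\label{lem:atom}
In $\LL$, let $\mathcal F$ be a proper $\lambda^+$-complete filter on an ordinal. Suppose that $j(\mathcal F)=\mathcal F$ and that $j$ fixes every element of some $E\in\mathcal F$. Then for some set $S$, the family $\mathcal F\cup\{S\}$ generates an ultrafilter $U$ of $\LL$, and $j(U)=U$.
\end{lemma}

\begin{proof}
Suppose that every $\mathcal F$-positive set splits into two positive sets. Using $\DC_\lambda$, split repeatedly along the tree $2^{\le\kappa_0}$, taking intersections at limits and splitting null sets arbitrarily. As $2^{\kappa_0}<\lambda$, some piece at level $\kappa_0$ is positive. The pieces split off along its branch form a sequence $\vec S=\langle S_\alpha:\alpha<\kappa_0\rangle$ of disjoint positive sets.

Then $j(\vec S)_{\kappa_0}$ is positive, so it contains some $\eta\in E$. Since $j(\eta)=\eta$, elementarity gives $\eta\in S_\alpha$ for some $\alpha<\kappa_0$. Hence $\eta\in j(\vec S)_\alpha$, contradicting disjointness.

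So some positive set $S$ does not split, and $\mathcal F\cup\{S\}$ generates an ultrafilter. This ultrafilter is fixed by $j$, because $j(S)\cap E=S\cap E$.
\end{proof}

\begin{proof}[Proof of Theorem (A)]
All filters and functions below are taken in $\LL$. Let $C_j\in\LL$ be the club of ordinals below $\lambda^+$ that are closed under $j$. Its points of cofinality $\omega$ are fixed by $j$.

Apply Lemma~\ref{lem:atom} to the club filter on $\lambda^+$ restricted to cofinality $\omega$. We get an ultrafilter $W$ with $j(W)=W$. It is normal by Theorem (B), being the restriction of a normal filter to a positive set. By $\DC$, the ultrapower of $\lambda^+$ by $W$ is an ordinal $u$.

First, $u\le\lambda^{++}$. Let $w$ be a wellorder of $\lambda^+$, and suppose $[f]_W<[f_w]_W$. For $W$-almost every $\gamma$, the ordinal $f(\gamma)$ is the position in $w\rest\gamma$ of some $\zeta<\gamma$. By normality, $\zeta$ is constant on a set in $W$. So $[f_w]_W$ has at most $\lambda^+$ predecessors. By Theorem~\ref{thm:tame}, the same is true of every element of $u$.

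Next, for a club $C\subseteq\lambda^+$, put
\[
C^*=\{[f]_W:\text{for all }\gamma<\lambda^+,\ \gamma<f(\gamma)\in C\text{ and }\cf(f(\gamma))=\omega\}.
\]
These sets are nonempty, and $C\subseteq D$ implies $C^*\subseteq D^*$. So they generate a proper filter $\mathcal F$ on $u$. It is definable from $W$, so $j(\mathcal F)=\mathcal F$. We check three properties.

\emph{$\mathcal F$ is closed under intersections of length $\lambda^+$.} Let $X_\xi\in\mathcal F$ for $\xi<\lambda^+$. By Corollary~\ref{cor:clubs}, there is a sequence of clubs $D_\xi$ with $D_\xi^*\subseteq X_\xi$. Let $D$ be their diagonal intersection. If $f$ is as in the definition of $D^*$, then $f(\gamma)\in D_\xi$ for all $\gamma\ge\xi$. Changing $f$ below $\xi$ shows that $[f]_W\in D_\xi^*$. Hence $D^*\subseteq\bigcap_\xi X_\xi$.

\emph{$\mathcal F$ contains the complement of every singleton.} Given $f$, let $C$ be the club of ordinals closed under $f$. No $\gamma$ satisfies $\gamma<f(\gamma)\in C$, so $[f]_W\notin C^*$.

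\emph{$j$ fixes every element of $C_j^*$.} Let $f$ be as in the definition of $C_j^*$. Its values are fixed by $j$. So if $j(\gamma)=\gamma$, then $j(f)(\gamma)=j(f(\gamma))=f(\gamma)$. Therefore $j([f]_W)=[j(f)]_W=[f]_W$.

By Lemma~\ref{lem:atom}, $\mathcal F$ together with one further set generates an ultrafilter on $u$. This ultrafilter is nonprincipal and closed under intersections of length $\lambda^+$. In particular $u\ge\lambda^{++}$. So $u=\lambda^{++}$, and the ultrafilter witnesses that $\lambda^{++}$ is measurable.
\end{proof}

\section{Open Questions}\label{sec:questions}

Martin showed that under AD the cardinals $\omega_n$, for $3\le n<\omega$, have cofinality $\omega_2$ (see \cite{Kanamori}). An analogue would seem to require a version of Theorem~\ref{thm:dom} for functions on $\lambda^{++}$, which our argument does not provide.

\begin{question}
Does $I_0$ imply that $\lambda^{+3}$ is singular in $L(\vlm)$?
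\end{question}

Steel showed that under AD, every uncountable regular cardinal of $L(\mathbb R)$ below its $\Theta$ is measurable there. By Woodin's theorem and Theorem (A), the corresponding statement holds for the first two regular cardinals above $\lambda$.

\begin{question}
Does $I_0$ imply that, in $L(\vlm)$, every regular cardinal strictly between $\lambda$ and $\Theta$ is measurable?
\end{question}

\begin{thebibliography}{99}

\bibitem{Cramer15} S. Cramer, Inverse limit reflection and the structure of $L(V_{\lambda+1})$, \emph{J. Math. Log.} 15 (2015).

\bibitem{Cramer17} S. Cramer, Implications of very large cardinals, in \emph{Foundations of Mathematics}, Contemp. Math. 690, Amer. Math. Soc., 2017.

\bibitem{CHMT} S. Cramer, M.-C. Ho, S. K. Miller Edwards, and N. Trang, Free left distributive algebras and a canonical extension, arXiv preprint, 2026.

\bibitem{Dimonte} V. Dimonte, I0 and rank-into-rank axioms, \emph{Boll. Unione Mat. Ital.} 11 (2018).

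\bibitem{DMR} V. Dimonte and L. Motto Ros, Generalized descriptive set theory at singular cardinals of countable cofinality, arXiv:2511.16188.

\bibitem{Goldberg} G. Goldberg, Even ordinals and the Kunen inconsistency, arXiv:2006.01084.

\bibitem{Jackson} S. Jackson, Structural consequences of AD, in \emph{Handbook of Set Theory}, Springer, 2010.

\bibitem{Kafkoulis} G. Kafkoulis, Coding lemmata in $L(V_{\lambda+1})$, \emph{Arch. Math. Logic} 43 (2004).

\bibitem{Kanamori} A. Kanamori, \emph{The Higher Infinite}, second edition, Springer, 2003.

\bibitem{Larson} P. B. Larson, \emph{The Stationary Tower}, University Lecture Series 32, Amer. Math. Soc., 2004.

\bibitem{Laver} R. Laver, Implications between strong large cardinal axioms, \emph{Ann. Pure Appl. Logic} 90 (1997).

\bibitem{Woodin} W. H. Woodin, Suitable extender models II: beyond $\omega$-huge, \emph{J. Math. Log.} 11 (2011).

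\end{thebibliography}

\end{document}
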